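# Improved Lower Bounds on the Colorability Threshold of Sparse Random Graphs by Spatial Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract**—Achlioptas and Moore proved in 2002 that the random graph $G(n,d/n)$ is 3-colorable with high probability for $d\le4.03$. This paper raises the bound to $4.445$; the conjectured threshold is about $4.69$. For every $q\ge3$, we prove $q$-colorability below the potential threshold $d_q^*$ of a scalar function. This also improves the best explicit bounds for $q=4,5,6,7$. The random graph is compared with a spatially coupled graph that is harder to color in probability, but that can be colored by a slowly advancing front. The profile of the front is the zero-energy solution of a Newton equation. The constant $d_3^*$ matches a value reported earlier for a relaxed problem, in which a vanishing fraction of the edges may be monochromatic. Here all edges are properly colored, and we show in addition that the true threshold is strictly larger than $d_3^*$.

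**Index Terms**—Random graphs, chromatic number, colorability threshold, spatial coupling, interpolation, list coloring, potential function.

## I. Introduction

The problem of finding the average degree at which a random graph ceases to be $q$-colorable goes back to Erdős and Rényi [1]. Achlioptas and Friedgut [2] showed that the transition is sharp. The value of the threshold is not known even for three colors.

Lower bounds for $q=3$ have come from algorithms. The 3-core is empty below average degree $3.35$ [3]. A list-coloring algorithm succeeds up to $3.847$ [4], and a version that prefers vertices of high degree succeeds up to $4.03$ [5]. To our knowledge, the last bound has remained the best proved one. The best upper bound is about $4.697$ [6], close to the value $4.69$ predicted by the cavity method [7].

For general $q$, the second moment method gives colorability for $d<2(q-1)\ln(q-1)$ [8], and much more for large $q$ [9]. Another lower bound is the condensation threshold, which is characterized in [10] by a variational problem over probability measures. It is at most $4$ for $q=3$. For $q\ge4$ its numerical estimates exceed the bounds of this paper, but we know of no rigorous certification of them.

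Spatial coupling was developed in coding theory, where it allows iterative decoding to reach the threshold of optimal decoding [11]. Hassani et al. [12] applied it to constraint satisfaction problems. The closest work to ours is by Achlioptas, Hassani, Macris, and Urbanke [13]. They proposed to obtain lower bounds by running unit-clause propagation on a coupled ensemble. Their bounds concern a *rough* threshold, for which a vanishing fraction of the constraints may be violated. Their paper concentrates on $K$-SAT and reports, for 3-coloring, $2.22$ edges per vertex, i.e., average degree $4.44$. The general strategy below, and this numerical value, are due to them.

The aim of this paper is to prove such a bound for proper colorings and to go beyond it. We first explain where the constant comes from. Suppose that each of the $q$ colors is deleted from the list of a vertex at rate one. By time $\lambda$, the color of the vertex is forced with probability

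$$g(\lambda)=p^{q-1}\{1+(q-1)e^{-\lambda}\},\qquad p=1-e^{-\lambda}.\tag{1}$$

A forced vertex deletes its color from the lists of its neighbors. On $G(n,d/n)$, the resulting avalanches stay subcritical if $(d/q)g'(\lambda)<1$ for all $\lambda$, which for three colors means $d<27/8$. On a coupled graph, this pointwise condition is replaced by the integrated condition $d<d_q^*$, where

$$d_q^*=q\inf_{\lambda>0}\frac{\lambda^2}{2G(\lambda)},\qquad G(\lambda)=\int_0^\lambda g=\lambda-\sum_{j=1}^q\frac{p^j}{j}+p^q.\tag{2}$$

We prove that $G(n,d/n)$ is $q$-colorable with high probability for all $d<d_q^*$. In particular, $d_3^*>4.445$, which closes more than 60% of the gap between the known bounds. We also prove that 3-colorability persists strictly beyond $d_3^*$. This second gain is not numerically significant, but it shows that the value in [13] is neither the threshold nor the limit of the method. We do not determine the threshold itself.

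The proof compares the *probabilities* of colorability, using the interpolation of Bayati, Gamarnik, and Tetali [14], so that no edge is discarded. It then prescribes the trajectory of the coloring algorithm in advance and keeps the algorithm on it by feedback. An exponential coupling kernel makes a suitable trajectory explicit. Here we use the reduction of a coupled profile to the motion of a particle in an inverted potential, together with conservation of energy, as in [15] and in Takeuchi, Tanaka, and Kawabata [16].

The paper is organized as follows. Section II defines the coupled graph and compares it with $G(n,d/n)$. Section III describes the coloring algorithm, and Section IV contains the main results. Section V constructs the trajectory and can be read independently. Section VI evaluates the bounds, and Section VII concludes. The two longer proofs are in the appendices.

### A. Notation

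The number of colors $q\ge3$ is fixed, and logarithms are natural. An event holds with high probability (w.h.p.) if its probability tends to one as the number of vertices grows. The all-one vector is $\boldsymbol1$, and $|\Gamma|$ is the number of vertices of a tree $\Gamma$. A dot denotes differentiation with respect to $t$. A multigraph with a loop is not colorable. Loops and pairs of parallel edges count as cycles.

## II. Graph Model

### A. Poisson Random Graphs

Let $V_1,\dots,V_L$ be disjoint classes of $N$ vertices each. For a symmetric nonnegative $L\times L$ matrix $\boldsymbol M$, define a random multigraph $\mathcal P(\boldsymbol M)$ as follows. Each ordered pair $(u,v)\in V_x\times V_y$, including $u=v$, independently contributes a Poisson number of edges with mean $M_{xy}/(2N)$. Two distinct vertices are thus joined by $M_{xy}/N$ edges on average. The uncoupled graph of average degree $d$ corresponds to $\boldsymbol M_d=(d/L)\boldsymbol1\boldsymbol1^{\mathrm T}$.

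**Proposition 1.** *Suppose that $\boldsymbol z^{\mathrm T}\boldsymbol M\boldsymbol z\ge\boldsymbol z^{\mathrm T}\boldsymbol M_d\boldsymbol z$ for all $\boldsymbol z\ge0$. Then $\mathcal P(\boldsymbol M_d)$ is at least as likely to be $q$-colorable as $\mathcal P(\boldsymbol M)$.*

*Proof:* We follow [14]. In a $q$-colorable graph, call two vertices equivalent if they have the same color in every proper $q$-coloring. Adding an edge destroys colorability exactly when its endpoints are equivalent. For an equivalence class $B$, let $\boldsymbol z_B=(|B\cap V_x|)_{x}$.

Let $F(s)$ be the probability that $\mathcal P((1-s)\boldsymbol M+s\boldsymbol M_d)$ is $q$-colorable. Differentiating with respect to the Poisson means gives

$$F'(s)=\frac1{2N}\,\mathbb E\Big[1_{\{\text{colorable}\}}\sum_B\boldsymbol z_B^{\mathrm T}(\boldsymbol M-\boldsymbol M_d)\boldsymbol z_B\Big]\ge0.$$

Hence $F(1)\ge F(0)$. ∎

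### B. Spatial Coupling

Fix $d_0\in[0,1/2]$, $d_1>0$, and a chain length $S>0$. Place class $x$ at position $s_x=\delta x$, where $\delta=S/L$, and let

$$K_{xy}=d_1\delta\,W(s_x-s_y),\qquad W(s)=\tfrac12e^{-|s|}.\tag{3}$$

**Definition 1 (Coupled Graph).** The coupled graph is $\mathcal P(d_0\boldsymbol I+\boldsymbol K)$. It is the union of independent graphs $\mathcal P(d_0\boldsymbol I)$ and $\mathcal P(\boldsymbol K)$, whose edges are called *inner* and *outer*, respectively.

Inner edges are needed only for going beyond $d_3^*$. On a first reading one may take $d_0=0$.

**Lemma 1.** *The matrix $d_0\boldsymbol I+\boldsymbol K$ satisfies the hypothesis of Proposition 1 with $d=d_0+d_1S/(S+2)$.*

*Proof:* Let $\psi(r)=\sum_xz_xe^{-(r-s_x)}1_{\{r\ge s_x\}}$ for $r\ge0$. Then $\boldsymbol z^{\mathrm T}\boldsymbol K\boldsymbol z=d_1\delta\int\psi^2$. Let $\vartheta(r)=1$ on $[0,S]$ and $\vartheta(r)=2e^{-(r-S)}$ for $r>S$. Direct integration gives $\int\vartheta\psi=\boldsymbol1^{\mathrm T}\boldsymbol z$ and $\int\vartheta^2=S+2$. By the Cauchy–Schwarz inequality,

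$$\boldsymbol z^{\mathrm T}\boldsymbol K\boldsymbol z\ge\frac{d_1S}{L(S+2)}(\boldsymbol1^{\mathrm T}\boldsymbol z)^2.$$

Finally, $\boldsymbol z^{\mathrm T}\boldsymbol z\ge(\boldsymbol1^{\mathrm T}\boldsymbol z)^2/L$. ∎

The expected number of inner cycles in one class is at most $\sum_{k\ge1}d_0^k/(2k)<1/2$. The inner graph is therefore a forest with probability at least $2^{-L}$. The component of a given vertex converges in law to the Galton–Watson tree $\mathcal T$ with Poisson($d_0$) offspring, and its size has an exponential tail uniformly in $N$.

## III. Iterative Coloring

### A. Local Rules

At any moment, each vertex is either colored or has a list of at least two colors. Initially all lists are full. The basic operation is to *delete* a color $a$ from a vertex $v$. It has no effect if $v$ is colored or if $a$ is not in its list. A local rule specifies how the inner tree containing $v$ reacts. We use two rules.

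**Example 1 (Lazy Rule).** Whenever a list shrinks to one color, its vertex receives that color, and the color is deleted from its inner neighbors. This is repeated as long as possible, and it takes no time.

Propagation in a tree reaches each vertex at most once, so no list becomes empty. Afterwards, adjacent colored vertices of the tree have different colors. The color of a colored vertex is also absent from the lists of its uncolored inner neighbors.

**Example 2 (Star Rule).** Let $q=3$, and fix $m\ge2$ and $\varepsilon\in(0,1)$. Each inner component that is a star with $m$ leaves is marked independently with probability $\varepsilon$. We apply the lazy rule with one addition. Suppose that a marked star has no colored vertex, its center has list $\{a_1,a_2\}$, and every leaf has list $\{a_2,a_3\}$, where $a_1,a_2,a_3$ are distinct. Then the center receives the color $a_1$.

The additional move preserves the two properties noted above. Both rules are symmetric in the colors.

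**Definition 2 (Response Function).** Give each pair $(v,a)$ an independent exponential *threshold* $\xi_{v,a}$ of mean one. In the *ideal evolution* of a tree, $a$ is deleted from $v$ at time $\xi_{v,a}$. The response function $\varphi(\lambda)$ is the probability that the root of $\mathcal T$ is colored by time $\lambda$. We write $\Phi(\lambda)=\int_0^\lambda\varphi$.

Given the unrooted tree, the root of $\mathcal T$ is uniform. Thus $\varphi$ is also the expected fraction of colored vertices. The ideal evolution of a tree $\Gamma$ is a finite Markov chain with jump rate at most $q|\Gamma|$, and $|\mathcal T|$ has all moments. It follows that $\varphi$ is nondecreasing, $\varphi(0)=0$, and $\varphi$ has two bounded continuous derivatives. If $d_0=0$, then $\varphi=g$.

### B. Coloring Algorithm

**Definition 3 (Schedule).** A schedule consists of $T>0$ and $C^1$ functions $\mu_1,\dots,\mu_L$ on $[0,T+1]$, with $\mu_x(0)=0$ and $\dot\mu_x>0$, such that for some $\gamma>0$,

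$$\frac1q\sum_yK_{xy}\,\varphi'(\mu_y(t))\,\dot\mu_y(t)\le(1-\gamma)\dot\mu_x(t)\quad\text{for all }x,t.\tag{4}$$

Its *height* is $\min_x\mu_x(T)$.

The left-hand side of (4) is the rate at which newly colored vertices delete a given color in class $x$. It is smaller than the prescribed rate, and the algorithm supplies the difference by artificial deletions.

Represent the outer edges between distinct vertices $u\in V_x$ and $v\in V_y$ by a Poisson process of rate $K_{xy}/N$ on $[0,1]$. The algorithm maintains *levels* $\ell_{x,a}$, initially zero, and we write $\tau_{x,a}=\mu_x^{-1}(\ell_{x,a})$. A vertex is *waiting* from the moment it is colored until its scan step begins. Each of the following steps lasts one unit of time.

1. **Push step.** If no vertex is waiting, a new *stage* begins. Set the *clock* to $t=\min_{x,a}\tau_{x,a}$, and stop if $t\ge T$. Otherwise choose a minimizing pair $(x,a)$. Delete $a$ from each vertex of $V_x$ at the points of an independent Poisson process of rate $1/N$. Meanwhile $\ell_{x,a}$ increases at speed $1/N$.

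2. **Scan step.** Otherwise, take a waiting vertex $u\in V_y$, and let $a$ be its color. Run through the Poisson processes of all pairs $\{u,v\}$ simultaneously. A pair is watched only while $v$ is uncolored and has $a$ in its list. If a point is seen, delete $a$ from $v$. Meanwhile $\ell_{x,a}$ increases at speed $K_{xy}/N$ for every $x$.

The local rule is applied after every deletion. For a small constant $\eta\in(0,1/2]$, the algorithm *aborts* if some $\tau_{x,a}$ reaches $t+\eta$, where $t$ is the current clock.

## IV. Main Results

### A. Analysis of the Algorithm

The first result reduces colorability of the coupled graph to a deterministic problem.

**Theorem 1.** *Fix $d_0,d_1,S$ and one of the two local rules. There is a constant $\Lambda_0$, independent of $L$, with the following property. If a schedule of height at least $\Lambda_0$ exists for a given $L$, then the coupled graph is $q$-colorable with probability bounded away from zero as $N\to\infty$.*

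*Proof:* See Appendix A. ∎

### B. Threshold Analysis

We use the sharp threshold theorem in the following form.

**Proposition 2 (Achlioptas and Friedgut [2]).** *For every $q\ge3$ there is a sequence $d_q(n)$ such that, for every $\epsilon>0$, the graph $G(n,d/n)$ is w.h.p. $q$-colorable if $d\le d_q(n)-\epsilon$, and is w.h.p. not $q$-colorable if $d\ge d_q(n)+\epsilon$.*

**Definition 4 (Potential Threshold).** For a response function $\varphi$, let

$$c(\varphi)=\inf_{\lambda>0}\frac{\lambda^2}{2\Phi(\lambda)}.$$

This number is positive because $\varphi'$ is bounded.

**Theorem 2.** *Let $\varphi$ be the response function of either local rule, with inner degree $d_0\in[0,1/2]$. If $d<d_0+q\,c(\varphi)$, then $G(n,d/n)$ is $q$-colorable w.h.p.*

*Proof:* Choose $d_1<q\,c(\varphi)$ and $S$ such that $d'=d_0+d_1S/(S+2)>d$. Theorem 4 in Section V supplies an $L$ and a schedule of height at least $\Lambda_0$. By Theorem 1, Lemma 1, and Proposition 1, $\mathcal P(\boldsymbol M_{d'})$ is $q$-colorable with probability bounded away from zero.

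Take $d''\in(d,d')$ and $N=\lceil n/L\rceil$. For large $n$ we have $1-e^{-d'/(LN)}\ge d''/n$, so $G(n,d''/n)$ can be realized as a subgraph of $\mathcal P(\boldsymbol M_{d'})$. Its probability of being $q$-colorable is therefore also bounded away from zero. Proposition 2 gives $\liminf_n d_q(n)\ge d''>d$, and the claim follows. ∎

Taking $d_0=0$ gives the explicit bounds, which are evaluated in Section VI.

**Corollary 1.** *For every $q\ge3$ and $d<d_q^*$, the graph $G(n,d/n)$ is $q$-colorable w.h.p. In particular, it is 3-colorable w.h.p. for all $d\le4.445$.*

The star rule colors a vertex before it is forced. This costs little, and it protects the leaves from being forced all at once. The balance is favorable when the star is large.

**Theorem 3.** *There is $d^\dagger>d_3^*$ such that $G(n,d/n)$ is 3-colorable w.h.p. for all $d<d^\dagger$.*

*Proof:* See Appendix B. ∎

## V. Construction of Schedules

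In this section, $\varphi:[0,\infty)\to[0,1]$ is any nonzero nondecreasing function with $\varphi(0)=0$ and two bounded continuous derivatives. The matrix $\boldsymbol K$ is given by (3).

**Theorem 4.** *Let $d_1<q\,c(\varphi)$, and fix $S,\Lambda_0>0$. For all sufficiently large $L$, there is a schedule of height at least $\Lambda_0$.*

### A. Continuum Limit

Put $c=d_1/q$ and choose $c'\in(c,c(\varphi))$. The potential $U(\lambda)=\lambda^2/2-c'\Phi(\lambda)$ satisfies

$$\Big(1-\frac{c'}{c(\varphi)}\Big)\frac{\lambda^2}2\le U(\lambda)\le\frac{\lambda^2}2.$$

The solution of

$$\Lambda'(s)=\sqrt{2U(\Lambda(s))},\qquad\Lambda(0)=1,\tag{5}$$

therefore exists on all of $\mathbb R$ and increases from $0$ to $\infty$. It describes a particle of zero energy in the potential $-U$. Differentiating gives the Newton equation $\Lambda''=\Lambda-c'\varphi(\Lambda)$. With $h=\Lambda'>0$ and $f=\varphi'(\Lambda)h\ge0$, one more differentiation gives

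$$h-h''=c'f.\tag{6}$$

**Lemma 2.** *We have $|h'|\le h$. Moreover, for every compact interval $I$ and every $s\in I$,*

$$c'\int_IW(s-r)f(r)\,dr\le h(s).\tag{7}$$

*Proof:* By (6), the ratio $\rho=h'/h$ satisfies $\rho'\le1-\rho^2$ on $\mathbb R$. If $\rho<-1$ somewhere, then $\rho$ blows up at a finite later point. If $\rho>1$ somewhere, it blows up at a finite earlier point. Thus $|\rho|\le1$.

Let $I=[\alpha,\beta]$, and let $b(s)$ be the left-hand side of (7). Then $b-b''=c'f$ on $I$, with $b'(\alpha)=b(\alpha)$ and $b'(\beta)=-b(\beta)$. Comparing with (6), we find $h-b=A_+e^s+A_-e^{-s}$ on $I$, where

$$2A_+e^\beta=h(\beta)+h'(\beta)\ge0,\qquad2A_-e^{-\alpha}=h(\alpha)-h'(\alpha)\ge0.$$

Hence $b\le h$ on $I$. ∎

### B. Proof of Theorem 4

Let $3\gamma=1-c/c'$. For a constant $t_0$ chosen below, define

$$\mu_x(t)=\Lambda(t-t_0-s_x)-\Lambda(-t_0-s_x).$$

Then $\mu_x(0)=0$ and $\dot\mu_x(t)=h(t-t_0-s_x)>0$. Lemma 2 implies $\dot\mu_y\le e^S\dot\mu_x$ for all $x,y$. Also $q^{-1}\sum_yK_{xy}\le cS/2$.

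Replacing $\varphi'(\mu_y(t))$ by $\varphi'(\Lambda(t-t_0-s_y))$ therefore changes the left-hand side of (4) by at most

$$\frac{cS}2\,e^S\,\|\varphi''\|_\infty\,\Lambda(-t_0)\,\dot\mu_x(t).$$

Fix $t_0$ so large that this is at most $\gamma\dot\mu_x(t)$. Then fix $T>0$ with $\Lambda(T-t_0-S)\ge\Lambda_0+\Lambda(-t_0)$, which ensures the required height. Neither choice depends on $L$.

After the replacement, the left-hand side of (4) is

$$c\,\delta\sum_yW(s_x-s_y)\,f(t-t_0-s_y).$$

This is a Riemann sum for $c\int_IW(s-r)f(r)\,dr$, with $I=[t-t_0-S,\,t-t_0]$ and $s=t-t_0-s_x\in I$. By (7), the integral is at most $(1-3\gamma)h(s)$. All arguments lie in a fixed compact set, on which $f$ is uniformly continuous and $h$ is bounded away from zero. For large $L$, the sum is thus at most $(1-2\gamma)\dot\mu_x(t)$, uniformly in $x$ and $t\in[0,T+1]$. This proves (4). ∎

## VI. Numerical Results

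A lower bound on $d_q^*$ can be certified by evaluating elementary functions at a single point.

**Lemma 3.** *The infimum in (2) is attained at a unique point $\lambda^*$, and $d_q^*=q\lambda^*/g(\lambda^*)$. If*

$$\lambda g(\lambda)>2G(\lambda)\quad\text{and}\quad g(\lambda)>\lambda g'(\lambda),\tag{8}$$

*then $\lambda<\lambda^*$ and $d_q^*>q\lambda/g(\lambda)$.*

*Proof:* The derivative $g'=q(q-1)e^{-2\lambda}p^{q-2}$ first increases and then decreases. The function $r=g-\lambda g'$ satisfies $r(0)=0$, $r'=-\lambda g''$, and $r(\infty)=1$. Hence $r$ is first negative and then positive.

The function $\zeta=\lambda g-2G$ satisfies $\zeta(0)=0$, $\zeta'=-r$, and $\zeta(\infty)=-\infty$. It is therefore positive up to a unique zero $\lambda^*$ and negative afterwards. The first assertion follows from $(G/\lambda^2)'=\zeta/\lambda^3$.

Under (8), we have $\lambda<\lambda^*$ and $r>0$ on $[\lambda,\lambda^*]$. The ratio $\lambda/g$ has derivative $r/g^2$, so it increases on this interval. ∎

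Table I lists points that satisfy (8). All entries follow from (1) and (2). The column $q\lambda/g$ is rounded down.

**TABLE I. Lower bounds on the $q$-colorability threshold.**

| $q$ | $\lambda$ | $g(\lambda)$ | $G(\lambda)$ | $g'(\lambda)$ | $\lambda g-2G$ | New bound $q\lambda/g$ | Previous bound |
|---|---|---|---|---|---|---|---|
| 3 | 1.0955 | 0.7393543 | 0.4049510 | 0.447 | $6.1\times10^{-5}$ | **4.445** | 4.03 [5] |
| 4 | 1.78 | 0.865308 | 0.769801 | 0.236 | $6.5\times10^{-4}$ | **8.228** | 6.59 [8] |
| 5 | 2.28 | 0.915184 | 1.042244 | 0.151 | $2.1\times10^{-3}$ | **12.456** | 11.09 [8] |
| 6 | 2.68 | 0.941420 | 1.261201 | 0.106 | $6.0\times10^{-4}$ | **17.080** | 16.09 [8] |
| 7 | 3 | 0.955965 | 1.430446 | 0.081 | $7.0\times10^{-3}$ | **21.967** | 21.50 [8] |

The first moment method shows that $G(n,d/n)$ is w.h.p. not $q$-colorable for $d>2\ln q/\ln(q/(q-1))$. Combined with Table I, this determines the chromatic number w.h.p. on the following intervals. It equals $4$ on $[5.42,8.228]$, $5$ on $[9.64,12.456]$, $6$ on $[14.43,17.080]$, and $7$ on $[19.66,21.967]$.

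## VII. Conclusions

We have proved that $G(n,d/n)$ is $q$-colorable with high probability below the potential threshold $d_q^*$. For three colors this raises the lower bound from $4.03$ to $4.445$, and the true threshold is strictly larger than $d_3^*$.

The spatial part of the argument depends on the local rule only through the scalar response function. Further improvements can therefore be sought by designing better rules on finite trees. How close such rules can come to the predicted value $4.69$ remains open.

## Appendix A: Proof of Theorem 1

Choose $\Lambda_0$ such that

$$\frac{d_1S}2\,q^2e^{-2\Lambda_0}\,\mathbb E|\mathcal T|^2\le\frac14.\tag{9}$$

Fix $L$ and a schedule of height at least $\Lambda_0$. Constants $C$ may depend on these, but not on $N$ or $\eta$. We will take $\eta$ small and then let $N\to\infty$.

By Section II-B, the following holds with probability bounded away from zero. The inner graph is a forest, and in each class the frequencies of all marked tree types and all moments of the component sizes approach their Galton–Watson values. We fix such a forest. In particular, for every function $F$ of polynomial growth in the size of the tree,

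$$\frac1N\sum_{\Gamma\subset V_x}F(\Gamma)\to\mathbb E\frac{F(\mathcal T)}{|\mathcal T|}.\tag{10}$$

We also assume that there is no outer loop. This event has probability $e^{-\operatorname{tr}\boldsymbol K/2}$ and is independent of everything below.

### A. Threshold Representation

A pair of vertices is watched in at most one scan step, since one endpoint must be colored and the other uncolored. Consequently, given the past, each color $a$ in the list of an uncolored $v\in V_x$ is deleted from outside its tree at a rate equal to the speed of $\ell_{x,a}$. These deletions are independent over $(v,a)$.

By memorylessness, the process of lists, colors, and levels has the same law if $a$ is deleted from $v$ when $\ell_{x,a}$ passes $\xi_{v,a}$. This is the threshold construction of Sellke [17]. We use it in the next two lemmas.

Let $\theta_{v,a}=\mu_x^{-1}(\xi_{v,a})$ if $\xi_{v,a}\le\mu_x(T+1)$, and let $\theta_{v,a}=\infty$ otherwise. On $[0,T+1]$ these variables have density at most $C$. Before an abort, when the clock is $t$, every threshold with $\theta<t$ has been passed and no threshold with $\theta>t+\eta$ has been passed.

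Call a tree *regular* if its finite $\theta$-values are pairwise more than $\eta$ apart. Before an abort, the thresholds of a regular tree are passed in increasing order. Such a tree therefore goes through the same sequence of states as in its ideal evolution.

### B. The Algorithm Follows the Schedule

**Lemma 4.** *If $\eta$ is small, then w.h.p. the algorithm does not abort.*

*Proof:* For an interval $J=[t,t']\subset[0,T+1]$, define $Y_{y,a}(J)$ as the sum of two quantities:

- the number of vertices of $V_y$ that receive color $a$, in the ideal evolution, at a threshold with $\theta\in J$;
- the total size of the irregular trees in $V_y$ that have a $\theta$-value in $J$.

Then $Y_{y,a}(J)$ bounds the number of vertices of $V_y$ that the algorithm colors $a$ at thresholds with $\theta\in J$.

A tree $\Gamma$ is irregular and has a $\theta$-value in $J$ with probability at most $C|\Gamma|^3\eta|J|$. The trees have independent thresholds. Hence (10), color symmetry, and Chebyshev's inequality give, w.h.p.,

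$$\frac{Y_{y,a}(J)}N\le\frac{\varphi(\mu_y(t'))-\varphi(\mu_y(t))}q+C\eta|J|+o(1).$$

This holds for all $J$ simultaneously, because $Y_{y,a}$ is monotone in $J$ and the endpoints can be rounded to an arbitrarily fine fixed grid.

Now integrate (4) over $J$, and recall that $\dot\mu_x$ is bounded away from zero. For small $\eta$ we obtain, w.h.p.,

$$\frac1N+\sum_y\frac{K_{xy}}NY_{y,a}(J)<\mu_x(t')-\mu_x(t)\tag{11}$$

for all $x,a$ and all $J$ with $|J|\ge\eta$.

Suppose that the algorithm aborts because $\tau_{x,a}$ reaches $t'=t_*+\eta$, where $t_*$ is the current clock. Consider the last stage whose push step used $(x,a)$, or the first stage if there is none. Let $t\le t_*$ be the clock of that stage. At its beginning, $\ell_{x,a}=\mu_x(t)$ and no vertex was waiting.

Since then, $\ell_{x,a}$ has been raised by at most one push step and by scan steps of vertices that were colored $a$ at thresholds with $\theta\in[t,t']$. Its increase is therefore at most the left-hand side of (11). But the increase equals $\mu_x(t')-\mu_x(t)$, a contradiction. ∎

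### C. Avalanches

For a vertex $u$, let $Z_u$ be the number of vertices waiting at the end of the scan step of $u$. Let $Z=\sum_uZ_u$.

**Lemma 5.** *If $\eta$ is small, there is a constant $C_1$ such that, with probability at least $2/3$ for large $N$, the algorithm stops without aborting and $Z\le C_1N$.*

*Proof:* In a given state, let $r(v,a)$ be the number of vertices that would become colored if $a$ were deleted from $v$. Put $R_{x,a}=\sum_{v\in V_x}r(v,a)$. We first show that, w.h.p., at all moments before an abort,

$$R_{x,a}\le N\{\varphi'(\mu_x(t))/q+C\eta\},\tag{12}$$

where $t$ is the clock.

Let $\bar t$ be the multiple of $\eta$ with $\bar t\le t<\bar t+\eta$. A regular tree with no $\theta$-value in $[\bar t,\bar t+2\eta]$ is in its ideal state at time $\mu_x(\bar t)$. In the ideal evolution, the mean of $\sum_aR_{x,a}$ is the derivative of the expected number of colored vertices. By symmetry and (10), the ideal value of $R_{x,a}/N$ thus converges in probability to $\varphi'(\mu_x(\bar t))/q$.

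A tree $\Gamma$ fails one of the two conditions with probability at most $C\eta|\Gamma|^2$, and it contributes at most $|\Gamma|^2$ to $R_{x,a}$. There are finitely many values of $\bar t$, and $\varphi'$ is Lipschitz. This proves (12).

Stop the process at the first abort or failure of (12). In a stage with clock $t$, give class $y$ the weight $\omega_y=\dot\mu_y(t)$. The weights lie between two positive constants, the smaller of which we call $\omega_{\min}$. Let $A$ be the total weight of the waiting vertices, plus the weight of the vertex being scanned multiplied by the remaining fraction of its step. Since $A=0$ between stages, changing the weights does not affect $A$.

During the scan step of a vertex $u\in V_y$ with color $a$, the quantity $A$ decreases at speed $\omega_y$. For each $v\in V_x$, it jumps by $\omega_xr(v,a)$ at rate $K_{xy}/N$. By (12), (4), and the symmetry of $\boldsymbol K$, the mean upward drift is

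$$\sum_xK_{xy}\,\omega_x\frac{R_{x,a}}N\le(1-\gamma)\omega_y+C\eta\le(1-\gamma/2)\,\omega_y.$$

The rate-weighted sum of the squared jumps is at most $CN^{-1}\sum_\Gamma|\Gamma|^3\le C$. The drift of $A^2$ during scan steps is therefore at most $-\gamma\omega_{\min}A+C$.

A push step starts from $A=0$, and the jumps have bounded first and second moment rates. It thus increases $A^2$ by at most $C$ in expectation. There are at most $LN$ scan steps. There are at most $CN$ push steps, since each raises a bounded level by $1/N$. Because $A^2\ge0$, we conclude that

$$\mathbb E\int_{\text{scan steps}}A\le CN.$$

A vertex that is waiting at the end of a scan step contributes at least $\omega_{\min}/2$ to the integral over the next step, which is again a scan step. If the algorithm stops normally, $Z$ is therefore at most $2/\omega_{\min}$ times the integral. The claim follows from Lemma 4, (12), and Markov's inequality. ∎

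### D. Completing the Coloring

Let $Q$ be the sum of $|\Gamma|^2$ over the trees that contain an uncolored vertex when the algorithm stops. At that moment all levels are at least $\Lambda_0$. An uncolored vertex must have two thresholds above $\Lambda_0$, which has probability at most $q^2e^{-2\Lambda_0}$. Hence, w.h.p.,

$$Q\le LN\{q^2e^{-2\Lambda_0}\,\mathbb E|\mathcal T|^2+o(1)\}.$$

Put $\kappa=\max_{x,y}K_{xy}=d_1S/(2L)$. By (9), we have $\kappa Q/N\le1/3$ w.h.p.

We now return to the graph and condition on a history of the algorithm with $Z\le C_1N$ and $\kappa Q/N\le1/3$. Such histories have probability at least $1/2$ for large $N$. The unwatched parts of the Poisson processes are still independent Poisson processes. The local rule has kept the partial coloring and the lists consistent along inner edges. There are three kinds of pairs to consider for outer edges.

*Two vertices of the same color $a$.* Suppose that $u$ was scanned before $v$. The watched part of the process of $\{u,v\}$ has no point, since $v$ could otherwise not have received $a$. If $v$ remained uncolored throughout the scan step of $u$, the entire process was watched. Otherwise $v$ is counted in $Z_u$. At most $Z$ pairs of this kind can therefore carry an edge. None of them does with probability at least $e^{-\kappa C_1}$.

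*A colored vertex $u$ and an uncolored vertex $v$.* If the color of $u$ is in the final list of $v$, then the entire process of $\{u,v\}$ was watched and had no point. The final lists are thus compatible with all colored neighbors.

*Two uncolored vertices.* These pairs have never been watched. A cycle of uncolored vertices with $k\ge1$ outer edges is specified by those edges and $k$ paths in inner trees, possibly of length zero. There are at most $Q^k$ choices of the paths. The expected number of such cycles is at most $\sum_{k\ge1}(\kappa Q/N)^k\le1/2$.

The first and third cases involve disjoint sets of pairs. With conditional probability at least $e^{-\kappa C_1}/2$, the partial coloring is therefore proper and the uncolored vertices span a forest. Their lists have size at least two, so the forest can be colored from them greedily. This gives a proper $q$-coloring with probability bounded away from zero. ∎

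## Appendix B: Proof of Theorem 3

Let $q=3$ and $d_0=1/2$. Write $c_0=d_0/3$, $c^*=d_3^*/3$, and $c_1=c^*-c_0>0$. By Theorem 2, it suffices to find a star rule with $c(\varphi)>c_1$.

### A. The Lazy Rule

Let $\varphi_0$ be the response function of the lazy rule, and let $\Phi_0$ be its integral. Until the root of $\mathcal T$ is colored, the subtrees of its children evolve as independent copies of $\mathcal T$. In these copies, the numbers of children that have received each color by time $\lambda$ are independent Poisson variables with mean $c_0\varphi_0(\lambda)$. It follows that

$$\varphi_0(\lambda)=g(\nu),\qquad\nu=\lambda+c_0\varphi_0(\lambda).$$

Substituting $\lambda=\nu-c_0g(\nu)$ gives $\Phi_0(\lambda)=G(\nu)-c_0g(\nu)^2/2$. Expanding both sides then verifies the identity

$$\frac{\lambda^2}2-c_1\Phi_0(\lambda)=\frac{c_1}{c^*}\Big\{\frac{\nu^2}2-c^*G(\nu)\Big\}+\frac{c_0}{2c^*}\{\nu-c^*g(\nu)\}^2.$$

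By Lemma 3, the right-hand side is nonnegative, and for $\nu>0$ it vanishes only at $\nu=\lambda^*$. Thus $2\Phi_0(\lambda)/\lambda^2$ has maximum $1/c_1$, attained only at

$$\lambda_1=\lambda^*-c_0g(\lambda^*)>1.0955-\tfrac16>0.9.$$

The ratio tends to zero as $\lambda\to0$ and as $\lambda\to\infty$.

### B. The Star Rule

Consider the ideal evolution of one marked star with $m$ leaves. Let $\Psi_m(\lambda)$ be the expected integral, over $[0,\lambda]$, of the number of colored vertices under the lazy rule minus that number under the star rule. The star rule has

$$\Phi=\Phi_0-\varepsilon\pi_m\Psi_m,$$

where $\pi_m>0$ is the limiting number of such stars per vertex.

The function $\Psi_m(\lambda)/\lambda^2$ is bounded and continuous on $(0,\infty)$. Suppose that $\Psi_m(\lambda_1)>0$. The perturbation then lowers $2\Phi_0/\lambda^2$ on a neighborhood of $\lambda_1$, and outside that neighborhood the ratio is bounded away from $1/c_1$. Hence $c(\varphi)>c_1$ for small $\varepsilon$. It remains to show that $\Psi_m(\lambda_1)>0$ for some $m$.

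The two rules agree until the star enters the state described in Example 2. This happens at most once. It requires that exactly one specified color be deleted from each of the $m+1$ vertices, and there are six assignments of $(a_1,a_2,a_3)$. The entrance time therefore has the defective density $6(m+1)e^{-3s}\beta(s)^m$, where $\beta(s)=e^{-2s}(1-e^{-s})$. Thus

$$\Psi_m(\lambda_1)=6(m+1)\int_0^{\lambda_1}e^{-3s}\beta(s)^mD_m(\lambda_1-s)\,ds,\tag{13}$$

where $D_m(t)$ is the expected difference accumulated during a time $t$ after the entrance.

To compute $D_m$, let the center have list $\{1,2\}$ and the leaves have list $\{2,3\}$. Under the star rule, the center is colored at once, and each leaf is colored at rate two by its own thresholds.

Under the lazy rule, the center stays uncolored until one of its own two colors is deleted or some leaf takes color 2. It is still uncolored after time $\sigma$ with probability

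$$e^{-2\sigma}\varrho(\sigma)^m,\qquad\varrho(\sigma)=\tfrac12(1+e^{-2\sigma}).$$

The center affects the leaves only if it takes color 2, which happens at rate one. In that case all uncolored leaves are colored immediately. If this occurs at time $\sigma$, each of them spends an additional expected time $B(t-\sigma)$ being colored, where $B(s)=(1-e^{-2s})/2$. Consequently,

$$D_m(t)=\int_0^te^{-2\sigma}B(t-\sigma)\,m\,e^{-2\sigma}\varrho(\sigma)^{m-1}\,d\sigma-\int_0^te^{-2\sigma}\varrho(\sigma)^m\,d\sigma.$$

As $m\to\infty$, the second integral tends to zero. The measure $m\,e^{-2\sigma}\varrho^{m-1}\,d\sigma=-d(\varrho^m)$ converges to a unit mass at $\sigma=0$. Therefore $D_m(t)\to B(t)>0$ uniformly on compact subsets of $(0,\infty)$. Moreover, $D_m(t)\ge-t$ for all $m$.

Finally, $\beta$ has its unique maximum at $s=\ln(3/2)<\lambda_1$. After normalization, the weight $e^{-3s}\beta(s)^m$ in (13) concentrates at this point. Hence $\Psi_m(\lambda_1)>0$ for large $m$, and we may take $d^\dagger=d_0+3c(\varphi)>d_3^*$. ∎
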